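\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\numberwithin{equation}{section}
\title{Realization and finiteness of crepant threefold contractions\\ of positive rank}
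\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The rank of a crepant threefold contraction is the number of divisors in its closed fiber. Rank zero is the compound Du Val case, the setting of the Brown--Wemyss realization conjecture. We treat all positive ranks. We prove the conjecture of Jefferson, Katz, Kim and Vafa that a numerically shrinkable surface in a Calabi--Yau threefold contracts holomorphically to a canonical singularity. We then show that in each positive rank there are only finitely many crepant resolutions up to flops and deformation, which answers the geometric form of their finiteness question. The main estimate is a sharp inequality between the Picard number, the degree and the length of a Gorenstein canonical threefold singularity. It extends both Noether's formula for del Pezzo surfaces and Scott's inequality for lattice polygons.
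\end{abstract}

\begingroup\small\tableofcontents\endgroup

\section{Introduction}

A realization theorem produces a crepant contraction from a numerical condition. When the closed fiber is a single curve, Brown and Wemyss proposed a condition on the growth of a Jacobi algebra \cite{BW21}. Bi settled the remaining Type E case of their conjecture \cite{Bi}, and the smooth irreducible flops are classified in \cite{BW26}. In these results the target is a compound Du Val (cDV) singularity. Every other Gorenstein canonical threefold singularity has a crepant divisor over its closed point \cite[Theorem~5.35]{KM}. This paper concerns the realization and classification problems for those singularities.

\begin{definition}\label{def:shrink}
Let \(X\) be a smooth complex threefold with trivial canonical bundle, and let \(S=S_1\cup\dots\cup S_r\subset X\) be a connected projective surface. We call \(S\) \emph{shrinkable} if there is a divisor \(J=\sum c_iS_i\), with real \(c_i\ge0\), such that
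\[
 J\cdot C\le0\ \text{ for every curve }C\subset S,
 \qquad J^2\cdot S_i>0\ \text{ for some }i.
\]
\end{definition}

Jefferson, Katz, Kim and Vafa introduced this condition to classify five-dimensional superconformal field theories. They conjectured that it gives a holomorphic contraction \cite[Section~3]{JKKV}. We prove this with no hypothesis on the singularities of \(S\).

\begin{theorem}[Realization]\label{thm:real}
Let \(S\subset X\) be shrinkable. After replacing \(X\) by a neighborhood of \(S\), there is a proper bimeromorphic crepant morphism \(\pi:X\to Y\) onto a normal Gorenstein space with canonical singularities, such that \(S=\pi^{-1}(y)\) for a point \(y\). The exceptional locus consists of \(S\) and finitely many noncompact surfaces, which are contracted to curves.
\end{theorem}

Now let \(Y=\Spec R\), where \((R,\fm)\) is a three-dimensional complete local Gorenstein \(\C\)-algebra with residue field \(\C\) and canonical singularities. A \emph{model} of \(Y\) is a projective crepant birational morphism \(\pi:X\to Y\) with \(X\) terminal and \(\Q\)-factorial. A \emph{crepant resolution} is a regular model. A divisor on \(X\) is \emph{compact} if it is supported in the closed fiber. Any two models differ by flops, and we use the same symbol for a divisor and its strict transforms.

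\begin{definition}
Let \(S_1,\dots,S_r\) be the compact prime divisors. We call \(r\) the \emph{rank} of \(Y\). For \(r\ge1\), put
\[
 a_i=\ord_{S_i}(\fm),\qquad Z=\sum a_iS_i,\qquad \ell=\sum a_i .
\]
We call \(\ell\) the \emph{length}. The \emph{degree} is \(k=Z^3\), computed on a model where \(-Z\) is nef. We write \(\rho\) for the Picard number of \(X/Y\).
\end{definition}

The degree is Reid's invariant, and \(Y\) has multiplicity \(\max(2,k)\) \cite[Section~2]{Reid80}. The difference \(\rho-r\) is known in physics as the flavor rank.

\begin{theorem}[Noether--Scott inequality]\label{thm:ineq}
If \(r\ge1\), then
\[
 \rho+k\le 3\ell+7 .
\]
Equality occurs in every rank. Moreover \(\ell\le\kappa r\) for an absolute constant \(\kappa\).
\end{theorem}

Rank zero contains infinitely many topological types, already among the \(cA_n\) singularities. Whether the list is finite in a given positive rank is recorded as unknown in \cite[Section~1]{JKKV}. A \emph{family of crepant resolutions} will mean a smooth formal scheme over a connected variety, with two properties. An ideal of definition cuts out a projective flat family of Cartier divisors, and every member is the completion of a crepant resolution along its closed fiber. Such families generate \emph{deformation equivalence}.

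\begin{theorem}[Finiteness]\label{thm:fin}
Fix \(r\ge1\).
\begin{enumerate}
\item For each \(Y\) of rank \(r\) one can choose a model \(X\), and an effective compact divisor \(J\) whose support is the closed fiber, so that for every \(n\) the schemes \(nJ\) form a bounded family. In particular these closed fibers have finitely many homeomorphism types.
\item Up to flops and deformation equivalence, there are finitely many crepant resolutions of rank \(r\).
\end{enumerate}
\end{theorem}

We do not enumerate the families. We also do not decide which abstract surfaces embed in a Calabi--Yau threefold.

In Theorem~\ref{thm:real} the conormal bundle of \(J\) is only nef, and there is no base over which to apply Kodaira's lemma. Section~\ref{sec:real} replaces that lemma by a section of an anti-ample bundle which exists only to finite order. This suffices for a base point free theorem on the formal neighborhood, in every dimension.

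The other two theorems rest on a linear form \(\gamma\) on compact divisors, equal to \(\frac12c_2(X)\) when \(X\) is regular. The following table records its behavior along an extremal ray that is negative on a compact prime divisor \(E\).
\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Contraction of the ray}&\textbf{Outcome}&\textbf{Proof location}\\
\midrule
Small&The flop lowers \(\gamma(E)\) by at least \(1\)&Lemma~\ref{lem:flop}\\
\(E\) to a point&\(\gamma(E)\ge-3\)&Proposition~\ref{prop:point}\\
\(E\) to a curve&\(\gamma(E)\ge-2\)&Proposition~\ref{prop:curve}\\
\bottomrule
\end{tabular}
\end{center}
The first and third rows come from one determinant on the marked ADE deformation space. Section~\ref{sec:ineq} combines the table with the identity \(\gamma(Z)=6-k\). Section~\ref{sec:fin} then bounds the cubic form and constructs a bounded polarization.

\subsection*{Relation to earlier work}
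\addcontentsline{toc}{subsection}{Relation to earlier work}

If \(-J\) is ample on \(S\), Theorem~\ref{thm:real} is Grauert's criterion \cite{Grauert}. Our proof of the nef case follows the Kawamata--Shokurov method \cite[Chapter~3]{KM}, with the finite-order section as the additional input. A finite list in rank two was proposed in \cite{JKKV} under simplifying assumptions. Katz and Nam studied the embedding problem for certain normal crossing surfaces \cite{KatzNam,Nam}. The toric case of Theorem~\ref{thm:ineq} recovers Scott's theorem \cite{Scott}.

The idea of controlling flops by the second Chern class is due to Wilson. He used it, together with the bounds \(c_2\cdot E\ge-6\) and \(c_2\cdot E\ge-4\) for rigid exceptional surfaces, to study compact smooth Calabi--Yau threefolds with given cubic form and second Chern class \cite[Sections~1--2]{Wilson}. For smooth threefolds, Lemma~\ref{lem:flop} is the formula used there, which builds on \cite{Friedman}, and Proposition~\ref{prop:point} follows from \cite{Gross}. We need both for terminal threefolds. Wilson's treatment of a divisor contracted to a curve uses a conic bundle over a smooth base. Proposition~\ref{prop:curve} assumes no such structure. Like the constructions in \cite{Bi}, it uses the marked deformation spaces of Katz and Morrison \cite{KatzMorrison}.

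\section{Realization of shrinkable divisors}\label{sec:real}

In the first two subsections, \(X\) is a complex manifold of dimension \(n\ge2\). We fix an effective integral divisor \(J=\sum c_iS_i\) with connected projective support \(S\), write \(\fX\) for the completion along \(S\), and put \(L=-J\). We assume that
\begin{equation}\label{eq:hyp}
 L\text{ is nef on }S,\qquad v=L^{n-1}\cdot J>0,\qquad
 \text{some line bundle }A\text{ on }\fX\text{ is ample on }S.
\end{equation}

\subsection{Sections of finite order}

\begin{lemma}\label{lem:approx}
For every \(\delta>0\) there are \(p\ge1\) and \(\sigma\in H^0(pJ,-A)\) with the following property. The ideal \(\mathfrak a\subset\cO_X\) generated by \(\cO(-pJ)\) and local lifts of \(\sigma\) has multiplicity at most \(\delta p\) at every point.
\end{lemma}

\begin{proof}
Since \(L\) is nef, \(h^i(J,jL-A)=O(j^{n-2})\) for \(i>0\) \cite[Theorem~1.4.40]{Laz}. Fix a small \(\delta'>0\) and put \(p'=\lceil\delta'p\rceil\). Filtering by powers of \(\cO(-J)\), we find that
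\[
 H^0(pJ,-A)\longrightarrow H^0(p'J,-A)
\]
has cokernel of dimension \(O(p^{n-1})\). Its target has dimension \(vp'^{\,n}/n!+O(p^{n-1})\). For large \(p\) we may therefore choose \(\sigma\) with nonzero image.

Put \(b_i=\ord_{S_i}\mathfrak a\) and \(D=\sum b_iS_i\). Then \(b_i<p'c_i\) for some \(i\). Whenever \(b_i<pc_i\), the section \(\sigma\) induces a nonzero section \(\sigma_i\) of \(-A-D\) on \(S_i\). Hence \(A^{n-2}\cdot S_i\cdot(A+D)\le0\). This bounds \(b_j\) by a fixed multiple of \(b_i\) for every \(S_j\) meeting \(S_i\). As \(S\) is connected, for small \(\delta'\) all \(b_j\) are bounded by a fixed multiple of \(p'\), and all \(\sigma_j\) are nonzero.

At a point of \(S_i\), the multiplicity of a lift of \(\sigma\) is at most the sum of the multiplicities of \(D\) and of the cycle \(\operatorname{div}\sigma_i\). The second is bounded by the degree of that cycle in a fixed projective embedding of \(S_i\). Both are \(O(p')\), with constants independent of \(\delta'\).
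\end{proof}

\subsection{A formal base point free theorem}

\begin{theorem}\label{thm:formal}
Assume \eqref{eq:hyp}, and assume that \(-K_X\) is nef on \(S\). Then a positive multiple of \(L\) is generated by its sections on \(\fX\). Moreover \(\fX\) is the completion along the closed fiber of a projective birational morphism \(X^{\mathrm f}\to\Spec R\), where \(X^{\mathrm f}\) is regular and \(R\) is a complete normal local domain.
\end{theorem}

\begin{proof}
Suppose that \(H^0(\fX,mL)\) has nonempty base locus in \(S\). We show that some multiple of \(mL\) has a strictly smaller base locus. Noetherian induction then proves the first assertion.

\smallskip\noindent\emph{(i) A resolution.}
Let \(\mathfrak b\subset\cO_X\) be the sum of \(\cO(-J)\) and the base ideal of \(mL\), and let \(c\) be its log canonical threshold. The multiplier ideal \(\cI=\mathcal J(\mathfrak b^c)\) defines a nonempty reduced subscheme \(V\) of the base locus. Choose \(\mathfrak a\) as in Lemma~\ref{lem:approx}, with \(1/\delta>c+2\).

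Let \(\mu:X'\to X\) be a log resolution of \(J,\mathfrak a,\mathfrak b\) with centers over \(S\). Let \(F_{\mathfrak a}\) and \(F_{\mathfrak b}\) be the divisors of the two ideals. We omit \(\mu^*\) from the notation. Then \(F_{\mathfrak b}\le J\). The divisor \(mL-F_{\mathfrak b}\) is nef on \(\mu^{-1}(S)\), because its line bundle is a quotient of a sum of copies of \(\cO\) and \(\cO((m+1)L)\).

Call a component \(G\) of \(\mu^{-1}(S)\) \emph{good} if it occurs in \(pJ-F_{\mathfrak a}\). On that divisor, \(\sigma\) generates \(\cO(-F_{\mathfrak a}-A)\). Therefore
\begin{equation}\label{eq:good}
 -F_{\mathfrak a}|_G\sim A|_G\qquad\text{if \(G\) is good.}
\end{equation}
The threshold of \(\mathfrak a\) is at least \(1/(\delta p)\). If \(G\) is not good, then \(\ord_G\mathfrak a=p\ord_GJ\), and so
\begin{equation}\label{eq:bad}
 1+\ord_GK_{X'/X}\ \ge\ \delta^{-1}\ord_GJ\ >\ (c+2)\ord_GJ .
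\end{equation}

\smallskip\noindent\emph{(ii) A filtration.}
Choose a general effective \(\Q\)-divisor \(\Theta\) supported on \(\mu^{-1}(S)\), with \(A-\Theta\) ample there. For a small rational \(\varepsilon>0\) and \(0\le u\le c+1\), put
\[
 B_u=\min(u,c)F_{\mathfrak b}+\max(u-c,0)J,\qquad
 \Delta_u=B_u+\varepsilon(F_{\mathfrak a}+\Theta)-K_{X'/X},\qquad
 \cI_u=\mu_*\cO(-\lfloor\Delta_u\rfloor).
\]
Then \(\cI_0=\cO_X\), \(\cI_c=\cI\) and \(\cI_{c+1}=\cI(-J)\). The higher direct images of \(\cO(-\lfloor\Delta_u\rfloor)\) vanish, since \(-K_{X'}-\Delta_u\) is \(\mu\)-ample. As \(\Theta\) is general, \(\lfloor\Delta_u\rfloor\) jumps along one component \(G\) at a time.

If \(G\) is not good, its coefficient stays below \(1\) by \eqref{eq:bad}, and the jump does not change \(\cI_u\). If \(G\) is good, the corresponding quotient of the filtration, twisted by \(qL\), has the same cohomology as the divisor
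\[
 (qL-\lfloor\Delta_u\rfloor+G)|_G
 =K_G+\{\Delta_u\}|_G+
 \bigl(qL-B_u-K_X-\varepsilon(F_{\mathfrak a}+\Theta)\bigr)|_G .
\]
For \(q\ge cm\), the divisor \(qL-B_u-K_X\) is nef, so the last term is ample by \eqref{eq:good}. By Kawamata--Viehweg vanishing, no quotient has higher cohomology.

\smallskip\noindent\emph{(iii) A new section.}
It follows that \(H^1\bigl((\cI/\cI(-J))(qL)\bigr)=0\) for all \(q\ge cm\). Applying this to \(q,q+1,\dots\) lifts every section of \(qL\) on \(V\) to \(\fX\). Consider the first \(u\le c\) at which a coefficient of \(\Delta_u\) reaches \(1\). Its component \(G\) is good, and all other coefficients are less than \(1\). Shokurov's nonvanishing theorem \cite[Theorem~3.4]{KM} gives a nonzero section of this quotient for all large \(q\). Since the other quotients have no \(H^1\), we get \(H^0(V,qL)\ne0\). For large \(q\) divisible by \(m\), some point of \(V\) is therefore not a base point of \(qL\).

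\smallskip\noindent\emph{(iv) The contraction.}
Generating sections of \(mL\) are formal functions \(z_0,\dots,z_e\) which generate the ideal of definition \(\cO(-mJ)\). They give a proper adic morphism \(\fX\to\operatorname{Spf}\C[[z_0,\dots,z_e]]\). Grothendieck's existence theorem, applied with \(A\), algebraizes it to a projective morphism with regular source \(X^{\mathrm f}\). Put \(R=H^0(X^{\mathrm f},\cO)\). Since \(v>0\), the image of \(J\) in \(\PP^e\) has dimension \(n-1\). This image lies in the closed fiber of the blow-up of \((z_0,\dots,z_e)\) in \(\Spec R\). Hence \(\dim R=n\), and \(X^{\mathrm f}\to\Spec R\) is birational.
\end{proof}

\subsection{Proof of the realization theorem}

\begin{lemma}\label{lem:reduce}
If \(S\subset X\) is shrinkable, then \eqref{eq:hyp} holds for some integral divisor \(J\) with support \(S\).
\end{lemma}

\begin{proof}
Take \(J\) as in Definition~\ref{def:shrink}. All \(c_i\) are positive, because \(S\) is connected and \(-J\) is nef. On the minimal resolution \(F_i\) of the normalization of \(S_i\), the divisor \(S_j\) is effective for \(j\ne i\), while \(S_i\) restricts to \(K_{F_i}\) plus an effective divisor. The cone theorem for these surfaces gives a constant \(c\) such that every \(S_j\)-negative extremal ray of \(\overline{NE}(S)\) contains a curve \(C\) with \(S_j\cdot C\ge-c\). A curve of least degree in the ray satisfies this inequality for all \(j\). Since \(J\cdot C\le0\), its vector \((S_j\cdot C)_j\) lies in a finite set. An extremal ray on which no \(S_j\) is negative is orthogonal to every \(S_j\). The divisors \(\sum c_iS_i\) with nef negative thus form a rational polyhedral cone, and we may take \(J\) integral with \(J^3>0\).

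Let \(A\) be ample on \(S\). The matrix \((A\cdot S_i\cdot S_j)\) is irreducible with nonnegative off-diagonal entries. We have \(A\cdot J\cdot S_i\le0\) for all \(i\), with strict inequality for some \(i\). The matrix is therefore negative definite. So every nonzero effective divisor \(D\) supported on \(S\) has a component with \(A\cdot D\cdot S_i<0\). The sequence
\[
 0\to\omega_{D-S_i}\to\omega_D\to\cO_{S_i}(D)\to0
\]
gives \(H^0(\omega_D)=0\) by induction, and hence \(H^2(\cO_D)=0\). By the exponential sequence, \(c_1(A)\) is the class of a line bundle on each \(pJ\). These bundles can be chosen compatibly, since the finite-dimensional spaces \(H^1(\cO_{pJ})\) satisfy the Mittag-Leffler condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Theorem~\ref{thm:formal} gives \(\pi^{\mathrm f}:X^{\mathrm f}\to\Spec R\) with trivial canonical bundle. Thus \(R\) is Gorenstein and canonical. Over the punctured spectrum, \(\pi^{\mathrm f}\) is the minimal resolution of finitely many curves of Du Val singularities. We show that it converges.

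\smallskip\noindent\emph{(i) The noncompact exceptional surfaces.}
Each is swept out by a flat family of curves over \(\C[[u]]\), with generic fiber \(\PP^1\) and special fiber supported in \(S\). This family is a formal arc in the Douady space of \(X\). Any arc in the open set of smooth rational curves not lying over the closed point is, up to reparametrization, one of these finitely many families. So our arc lies on a one-dimensional formal component. Formal components of an analytic germ are analytic. The surfaces are therefore completions of analytic surfaces in \(X\), swept out by families over discs. Let \(N\) be their union.

Identifying parameters whose curves meet gives a finite quotient of the punctured discs, which is again a union of punctured discs. Its coordinate defines a continuous function \(\tau\) on \(S\cup N\). This function vanishes exactly on \(S\), is holomorphic elsewhere, and is proper over a small disc. After replacing \(\tau\) by a power, it is holomorphic on \(S\cup N\).

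\smallskip\noindent\emph{(ii) An ample conormal bundle.}
Choose an effective divisor \(G\) with support \(N\) such that \(-G\) is relatively very ample over the punctured spectrum. The blow-up of \(\fm\cdot\pi^{\mathrm f}_*\cO(-G)\) agrees with \(X^{\mathrm f}\) outside the closed fiber. A further blow-up, centered in the closed fiber, dominates \(X^{\mathrm f}\) \cite[Section~5.7]{RG}. It carries an effective Cartier divisor \(D\), whose support is the preimage of \(S\cup N\), with \(-D\) ample. Outside the closed fiber \(D\) is a multiple of \(G\). The new space is therefore the blow-up of \(X^{\mathrm f}\) in an ideal containing a power of \(\cO(-J)\). Such an ideal is analytic, so we obtain an analytic blow-up \(X'\to X\) containing \(D\). By Serre vanishing we may replace \(D\) by a multiple so that \(H^1(D,-jD)=0\) on the formal model for all \(j\ge1\).

\smallskip\noindent\emph{(iii) Extension of \(\tau\) to \(D\).}
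On the resolution of a Du Val singularity, one passes from the reduced exceptional curve to the fundamental cycle by Laufer's sequence, and then through the multiples of that cycle. These steps can be chosen invariant under diagram automorphisms. They are square-zero extensions whose ideals have no \(H^1\). Adding steps supported over \(\tau=0\), we reach a space containing \(D\) from \(D_{\mathrm{red}}\). At each step, the first direct image of the ideal under \(\tau\) is a torsion module. The connecting map \(\partial\) into this module is a derivation, so \(\partial(\tau^j)=j\tau^{j-1}\partial\tau\) vanishes for large \(j\). Hence a power of \(\tau\) extends to \(D\).

\smallskip\noindent\emph{(iv) Blowing down.}
Let \(f:D\to D'\) be the Stein factorization of this function. The bundle \(\cO_D(-D)\) is \(f\)-ample, and \(R^1f_*\cO_D(-jD)=0\) for \(j\ge1\). The vanishing holds over the origin by (ii), and elsewhere because the fibers are Du Val configurations. Under these two conditions, Fujiki's theorem \cite[Theorem~2]{Fujiki} extends \(f\) to a proper map \(X'\to Y\) which is an isomorphism outside \(D\). It factors through \(X\), and we replace \(Y\) by its normalization. Since \(K_X\) is trivial, \(Y\) is Gorenstein and canonical, and \(X\to Y\) is crepant.
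\end{proof}

\section{The second Chern class}\label{sec:chern}

From now on \(X\) is a model of a singularity \(Y\) of rank \(r\ge1\). We use the minimal model program and vanishing theorems over a complete local base \cite{LM}, and differentials are continuous. The threefold \(X\) has isolated hypersurface singularities and trivial canonical bundle. Every divisor on it is Cartier \cite[Lemma~5.1]{Kawamata}.

Put \(\gamma(S_i)=6\chi(\cO_{S_i})-S_i^3\) and extend linearly. Riemann--Roch on the Gorenstein surfaces \(S_i\) gives, by induction on the effective compact divisor \(D\),
\begin{equation}\label{eq:rr}
 6\chi(\cO_D)=D^3+\gamma(D).
\end{equation}
We write \(b(x)=(x^3-x)/6\).

\subsection{A determinant on the marked ADE deformation space}

Let \(X_0\to V_0\) be a crepant partial resolution of a Du Val singularity with Cartan space \(\mathfrak h\). Let \(W_0\) be the Weyl group of the curves contracted on passing from the minimal resolution to \(X_0\). The versal deformation \(\mathcal Y\) of \(X_0\) has as its base the completion \(P\) of \(\mathfrak h/W_0\). It has a small contraction onto a deformation \(\mathcal Z\) of \(V_0\) \cite[Theorem~3]{KatzMorrison}. A positive root \(\alpha\) determines a curve class \(\beta_\alpha\) on \(X_0\), and each exceptional curve of \(X_0\) arises from a simple root.

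The space \(\mathcal Z\) is a double cover of a regular local scheme. Its covering involution \(\iota\), which acts over \(P\), therefore acts by \(-1\) on the class group. Since the contraction is small, every line bundle \(M\) on \(\mathcal Y\) satisfies
\begin{equation}\label{eq:iota}
 H^0(M)\cong\iota^*H^0(M^{-1}).
\end{equation}

\begin{lemma}\label{lem:det}
Suppose \(M^{-1}\) is ample, and put \(d_\alpha=-M\cdot\beta_\alpha\). Then \(H^1(\mathcal Y,M)\) is the cokernel of a square matrix over \(\cO_P\) whose determinant is a unit times \(\prod_{\alpha>0}\alpha^{b(d_\alpha)}\).
\end{lemma}

\begin{proof}
Since \(H^1(X_0,M^{-1})=0\), the module \(H^0(M^{-1})\) is flat over \(P\), and its central fiber is torsion-free over \(V_0\). By \eqref{eq:iota} the same holds for \(H^0(M)\). A cover by two affine sets gives a flat resolution
\[
 0\to H^0(M)\to C^0\to C^1\to H^1(M)\to0 .
\]
On the central fiber the first map is generically injective over \(V_0\), hence injective. Thus the finite torsion \(\cO_P\)-module \(H^1(M)\) has projective dimension at most one.

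The module is supported on the images of the hyperplanes \(\alpha=0\) with \(\beta_\alpha\ne0\). At a general point of such a hyperplane, \(\mathfrak h\to\mathfrak h/W_0\) is \'etale, and a transversal arc gives a curve with normal bundle \(\cO(-1)^2\). There \(H^1(M)\) has length \(\sum_{j\ge0}(j+1)h^1(\PP^1,\cO(j-d_\alpha))=b(d_\alpha)\).
\end{proof}

Let \(g:X\to V\) be a birational contraction over \(Y\) whose fiber over a closed point \(x\) is a curve. No crepant divisor is centered at \(x\), so \(V\) is cDV there. For a general function \(t\) vanishing at \(x\), inversion of adjunction shows that \(t=0\) defines a crepant partial resolution \(X_0\to V_0\). Over the completion at \(x\), the threefold \(X\) is thus pulled back from \(\mathcal Y\) by an arc in \(P\).

\begin{lemma}\label{lem:flop}
Let \(g\) be small, and suppose that some effective compact divisor or its negative is \(g\)-ample. Then the corresponding flop \(X^+\) is a model. There is a finite list of effective contracted curve classes \(\beta_j\), containing the class of each flopping curve, such that for every compact divisor \(D\)
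\[
 \gamma_{X^+}(D)=\gamma_X(D)+\sum_jD\cdot\beta_j,\qquad
 (D^3)_{X^+}=(D^3)_X-\sum_j(D\cdot\beta_j)^3 .
\]
\end{lemma}

\begin{proof}
Over each completed local ring of \(V\), the involution \(\iota\) identifies \(X^+\) with \(X\) and negates divisor classes \cite{Kollar89}. Hence \(X^+\) is terminal and factorial, and the statement is symmetric in \(X\) and \(X^+\). Take \(D\) effective, compact and \(g\)-ample. On \(X^+\) the sheaf \(\cO(-D)\) has no higher direct image, so
\[
 \chi_X(\cO_D)-\chi_{X^+}(\cO_D)=\operatorname{length}R^1g_*\cO(-D).
\]
For a nonzero class \(\beta\), the product of the positive roots with \(\beta_\alpha=\beta\) is \(W_0\)-invariant. Let \(n_\beta\) be its order along the arc. This is a positive integer whenever such roots exist. By Lemma~\ref{lem:det}, the length is the sum of the numbers \(n_\beta\,b(D\cdot\beta)\) over all contracted fibers. Both sides are polynomials in \(D\). Comparing cubic and linear terms by \eqref{eq:rr} proves the lemma.
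\end{proof}

\subsection{A divisor contracted to a point}

We use the following observation twice. Let \(\Gamma\cong\PP^1\) be a compact curve in \(X\), and let \(\mathcal C\) be a locally free rank-two quotient of its conormal sheaf. The rule \((f_1\wedge f_2)\otimes dh\mapsto df_1\wedge df_2\wedge dh\) gives a nonzero map \(\det\mathcal C\otimes\omega_\Gamma\to\omega_X|_\Gamma\). Hence
\begin{equation}\label{eq:conormal}
 \deg\mathcal C\le2 .
\end{equation}

\begin{proposition}\label{prop:point}
If an extremal contraction maps a compact prime divisor \(E\) to a point, then \(\gamma(E)\ge-3\).
\end{proposition}

\begin{proof}
The surface \(E\) is Gorenstein, \(H=-K_E\) is ample, and \(\chi(\cO_E)=1\) by vanishing. Put \(e=E^3\), so that \(\gamma(E)=6-e\), and suppose \(e\ge10\). By the classification of Gorenstein del Pezzo surfaces \cite{HW}, \cite[Theorem~1.1 and Corollary~4.10]{Reid94}, the divisor \(H\) embeds \(E\) in \(\PP^e\). Moreover, either \(E\) is a cone, or \(E\) is nonnormal and its normalization \(\nu:F\to E\) is a smooth rational scroll. The vertex of a cone has embedding dimension \(e>4\), which is impossible in \(X\).

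In the second case the conductor \(\Sigma\subset F\) has class \(-K_F-H\). Thus \(H\cdot\Sigma=2\), \(\chi(\cO_\Sigma)=1\), and \(K_F^2=8\) gives \(\Sigma^2=4-e\). The conductor \(\Gamma\subset E\) has Hilbert polynomial
\[
 \chi(\Sigma,jH)-\chi(F,jH)+\chi(E,jH)=j+1,
\]
so it is a line. Its ideal in \(E\) is \(\nu_*\cO_F(-\Sigma)\). Hence \(\nu_*\cO_\Sigma(-\Sigma)\) is a rank-two quotient of its conormal sheaf. This quotient has degree \(-\Sigma^2-1=e-5\), contradicting \eqref{eq:conormal}.
\end{proof}

\subsection{A divisor contracted to a curve}

\begin{proposition}\label{prop:curve}
If an extremal contraction \(g:X\to V\) maps a compact prime divisor \(E\) onto a curve \(B\), then \(\gamma(E)\ge-2\).
\end{proposition}

\begin{proof}
We embed \(X\) in a formal fourfold on which the contraction becomes small, and apply Lemma~\ref{lem:det} there.

Since \(E\) is irreducible, \(V\) has transversal type \(A_1\) or \(A_2\) at a general point of \(B\). The positive roots at these points are parametrized by smooth projective curves \(B_j\), of genus \(g_j\). Let \(d_j\) be the degree of \(-E\) on the corresponding roots. In type \(A_1\), the only curve \(B_1\) is the normalization of \(B\), and \(d_1=2\). In type \(A_2\), the normalization \(B_2\) parametrizes the highest root, with \(d_2=2\). A double cover \(B_1\) of it parametrizes the simple roots, with \(d_1=1\).

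\smallskip\noindent\emph{(i) The fourfold.}
Let \(\cN\) be the pullback of a sufficiently ample line bundle on \(V\). Since \(X\) has isolated singularities of depth three,
\[
 \operatorname{Ext}^1(\Omega_X,\cN)=H^1(X_{\mathrm{reg}},\Omega^2\otimes\cN).
\]
Integrating a class \(\xi\) in this group over the components of the general fibers gives a rational section \(\eta_1\) of \(\omega_{B_1}\otimes\cN\). Its value is the obstruction to deforming that component. Every regular section occurs. Indeed, pull a section \(\eta\) back to a resolution of \(E\), and let \(\xi\) be its Gysin image. Then \(\eta_1=-2\eta\) in type \(A_1\). In type \(A_2\) we get \(\eta_1=-2\eta+\eta'\), where \(\eta'\) is the conjugate of \(\eta\). Both operators are invertible.

In type \(A_2\), let \(\eta_2\) be the trace of \(\eta_1\) to \(B_2\). Call a point of \(B\) \emph{special} if \(V\) is not equisingular along \(B\) there. We choose \(\xi\) so that the \(\eta_j\) are regular and have no zeros over special points.

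For \(j\ge1\), the groups \(\operatorname{Ext}^2(\Omega_X,\cN^j)\) and \(H^2(X,\cN^j)\) vanish, because \(R^2g_*=0\). Hence the first-order thickening given by \(\xi\) extends to a formal fourfold \(\mathcal X\), in which \(X\) is a Cartier divisor with conormal bundle \(\cN\). The bundle \(\cO(E)\) extends to a line bundle \(M\). Since \(R^1g_*\cO_X=0\), the contraction extends to \(g:\mathcal X\to\mathcal V\).

Near a point of \(B\), let \(s\) be an equation for \(X\). Then \(\mathcal X\) is pulled back from \(\mathcal Y\) by a map \(\Spec\C[[t,s]]\to P\). At a nonspecial point, a root parametrized by \(B_j\) pulls back, up to a unit, to \(s\eta_j(t)+O(s^2)\). In particular \(\mathcal X\to\mathcal V\) is small.

\smallskip\noindent\emph{(ii) An Euler characteristic.}
For \(n\ge1\) put \(\cH=R^1g_*M^n\), and let \(\mathfrak q\) be the image of \(g_*M^n\) in \(g_*\cO_X(nE)=\cO_V\). There is an exact sequence
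\begin{equation}\label{eq:four}
 0\to\cO_V/\mathfrak q\to\cH(-X)\xrightarrow{\ s\ }\cH\to R^1g_*\cO_X(nE)\to0 .
\end{equation}
The isomorphism \eqref{eq:iota} also holds locally on \(\mathcal X\). Reducing it modulo \(s\) identifies \(\mathfrak q\) with \(\iota^*g_*\cO_X(-nE)\). This is the ideal \(g_*\cO_X(-nE)\), since \(\iota\) permutes the crepant divisors. Isomorphic ideals of height at least two in a normal domain are equal. Thus \(\cO_V/\mathfrak q=Rg_*\cO_{nE}\).

The sequence \(0\to\cO_X\to\cO_X(nE)\to\omega_{nE}\to0\) shows that \(R^1g_*\cO_X(nE)\) has Euler characteristic \(-\chi(\cO_{nE})\). In \eqref{eq:four} we therefore have
\[
 \chi(\operatorname{coker}s)-\chi(\ker s)=-2\chi(\cO_{nE}).
\]

\smallskip\noindent\emph{(iii) The same number from the determinant.}
The \(s\)-power torsion of \(\cH\) contributes \(-\deg_B\cN\) times its generic length. By Lemma~\ref{lem:det}, this is \(-\sum_jb(nd_j)\deg_{B_j}\cN\). At each point of \(B\), the torsion-free quotient contributes the order in \(t\) of the determinant, after removing the power of \(s\) and setting \(s=0\). The nonspecial points count the zeros of the \(\eta_j\), and give
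\[
 \sum_jb(nd_j)(\deg_{B_j}\cN+2g_j-2).
\]
At a special point we group the positive roots by the degree \(d\) of \(-E\). The product of each group is \(W_0\)-invariant. So these points contribute \(\sum_{d\ge1}e_d\,b(nd)\), with integers \(e_d\ge0\) independent of \(n\). Comparing coefficients of \(n\) and \(n^3\) yields
\begin{equation}\label{eq:curve}
 2\gamma(E)=\sum_j(2g_j-2)d_j+\sum_de_dd,\qquad
 -2E^3=\sum_j(2g_j-2)d_j^3+\sum_de_dd^3 .
\end{equation}
This proves the proposition unless the type is \(A_2\) and all \(g_j\) and \(e_d\) vanish.

\smallskip\noindent\emph{(iv) The remaining case.}
Here \eqref{eq:curve} gives \(E^3=9\) and \(\chi(\cO_E)=1\). As \(Rg_*\cO_E=\cO_B\), the curve \(B\) is \(\PP^1\). The fibers of the flat map \(E\to B\) are Gorenstein, with \(H^1(\cO)=0\) and ample anticanonical bundle of degree two. They are therefore conics in \(\PP(\mathcal E)\), where \(\mathcal E=g_*\omega_E^{-1}\) has rank three and degree \(7\).

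The general conic is a line pair. Its vertex traces a section \(\Gamma\), given by a quotient \(\mathcal E\to\cO(\lambda)\) with kernel \(\mathcal K\). By adjunction the equation of \(E\) is a section of \((\operatorname{Sym}^2\mathcal K)(-5)\). Its discriminant has degree \(4-2\lambda\). It is not a square, because \(E\) is irreducible, so \(\lambda\le1\). The conormal sheaf of \(\Gamma\) in \(E\) is then \(\mathcal K(-\lambda)\), of degree \(7-3\lambda\ge4\). This contradicts \eqref{eq:conormal}.
\end{proof}

\section{Proof of the Noether--Scott inequality}\label{sec:ineq}

For a compact prime divisor \(E\), let \(\rho(E)\) be the dimension of the subspace of \(N_1(X/Y)\) spanned by its curves.

\begin{proposition}\label{prop:prime}
On every model, \(\rho(E)\le\gamma(E)+4\). In particular \(\gamma(E)\ge-3\).
\end{proposition}

\begin{proof}
Run the \(E\)-minimal model program. By the negativity lemma \(E\) never becomes nef, so a sequence of flops leads to a contraction of \(E\). Modulo the flopping ray, the span of the curves of \(E\) is the same before and after a flop. So each flop lowers \(\rho(E)\) by at most one, while it lowers \(\gamma(E)\) by at least one. At the last step, either \(\rho(E)=1\) and \(\gamma(E)\ge-3\), or \(\rho(E)\le2\) and \(\gamma(E)\ge-2\).
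\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
The system \(|-Z|\) has no fixed divisor, so flops make \(-Z\) nef. It is then semiample. Being exceptional and nonzero, it has \(k=Z^3\ge1\), and the support of \(Z\) is the whole closed fiber. Since \(\pi_*\cO(-Z)=\fm\), vanishing gives \(\chi(\cO_Z)=1\). Thus
\begin{equation}\label{eq:Z}
 \gamma(Z)=6-k .
\end{equation}
We can order the \(S_i\) so that each meets the union of its predecessors. The divisors are Cartier, so each such intersection contains a curve. Hence
\[
 \rho-1\le\sum_i(\rho(S_i)-1)\le\sum_ia_i(\gamma(S_i)+3)=6-k+3\ell .
\]
The quotient singularity \(\frac1{2r+1}(1,1,-2)\) is resolved by one plane and \(r-1\) Hirzebruch surfaces. It has \(\rho=\ell=r\), and \eqref{eq:Z} gives \(k=2r+7\). So equality holds for it.

Finally, extract a Koll\'ar component over the closed point \cite[Lemma~1]{Xu}. It is a klt log del Pezzo surface with standard coefficients, so it has a \(\kappa\)-complement for an absolute constant \(\kappa\) \cite[Theorem~1.7]{Birkar}. The complement extends to the threefold \cite{PS}. Its image in \(Y\) is a log canonical boundary \(\kappa^{-1}\operatorname{div}(h)\) with \(h\in\fm\). Each \(S_i\) has log discrepancy one, so \(a_i\le\ord_{S_i}h\le\kappa\).
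\end{proof}

\begin{remark}
For the anticanonical cone over a smooth del Pezzo surface we have \(\ell=1\), and equality is Noether's formula. For the toric singularity of a lattice polygon with \(r\ge1\) interior points and \(p\) boundary points, we have \(\ell=r\) and \(\rho=r+p-3\). Toric double points are cDV, so \(k\ge3\). We obtain Scott's inequality \(p\le2r+7\). Whenever \(Z\) is reduced, the flavor rank is at most \(2r+6\).
\end{remark}

\begin{corollary}
Suppose that a crepant resolution of rank \(r\ge1\) has a basic tilting bundle, and let \(Q\) be the quiver of its endomorphism algebra. The skew-symmetrized adjacency matrix of \(Q\) has rank \(2r\), and \(Q\) has at most \((3\kappa+1)r+7\) vertices.
\end{corollary}

\begin{proof}
The projective and simple modules give dual bases of \(K_0(X)\) and of the Grothendieck group with compact support. By Riemann--Roch, the second group has a rational basis consisting of a point, \(\rho\) curves and the \(r\) surfaces. So \(Q\) has \(1+\rho+r\) vertices. The matrix in question is the Euler form on this group. It vanishes on pairs of classes of dimension at most one, and it pairs curves with surfaces with rank \(r\).
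\end{proof}

\section{Proof of the finiteness theorem}\label{sec:fin}

In this section \emph{bounded} means bounded in terms of \(r\) alone. By effective base point freeness \cite{Kollar93} in its relative form, there is an absolute constant \(m_0\) with the following property. On any model, \(m_0D\) is generated when \(D\) is nef, and very ample when \(D\) is ample.

\subsection{The cubic form}

\begin{lemma}\label{lem:rays}
On all models the numbers \(\gamma(S_i)\) are bounded. Every extremal ray contains a curve \(C\) for which the vector \((S_i\cdot C)_i\) is bounded.
\end{lemma}

\begin{proof}
The flops that make \(-Z\) nef raise \(\gamma(Z)\). By \eqref{eq:Z}, we have \(\sum a_i\gamma(S_i)\le5\) on every model. Since \(\gamma(S_i)\ge-3\) and \(1\le a_i\le\kappa\), each \(\gamma(S_i)\) is bounded.

We may assume that some \(S_i\) is nonzero on the ray. This excludes the contraction of a noncompact divisor. If the ray is small, Lemma~\ref{lem:flop} bounds \(|S_i\cdot C|\) by the change in \(\gamma(S_i)\). If it contracts \(S_j\), then \(S_j\) is covered by curves \(C\) in the ray with \(-S_j\cdot C\le3\). For a general one, \(S_i\cdot C\ge0\) when \(i\ne j\), and \(Z\cdot C\le0\). These inequalities bound the vector.
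\end{proof}

The finitely many possible nonzero vectors define a hyperplane arrangement in \(\bigoplus\mathbb RS_i\), depending only on \(r\). In each open chamber we fix an integral divisor that stays in the chamber after adding any divisor with coefficients in \([-3,3]\). We call these finitely many divisors \emph{standard}.

Choose an \(\fm\)-primary ideal \(\mathfrak c\) whose Rees valuations include all the \(S_i\). The divisor \(\sum\ord_{S_i}(\mathfrak c)S_i\) is negative on every covering family of curves of every \(S_i\), on every model. So there is a standard divisor \(J\) which is negative on all rays that contract a compact divisor. Put \(L=-J\). The \(L\)-minimal model program consists of flops only. Hence \(|m_0L|\) has no fixed divisor on any model. On a model where \(L\) is nef, so is \(L+D\) for every compact \(D\) with coefficients in \([-3,3]\). On such a model \(J\) is effective and its support is the closed fiber.

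\begin{lemma}\label{lem:cubic}
On all models the numbers \(S_i\cdot S_j\cdot S_h\) are bounded.
\end{lemma}

\begin{proof}
First suppose that \(L\) is nef. If \(D\) is compact and \(-D\) is nef, then \(D\) is effective, and vanishing gives
\[
 D^3=\lim_{n\to\infty}6n^{-3}\dim R/\pi_*\cO(-nD).
\]
Thus \(D\le cZ\) implies \(0\le D^3\le c^3k\). By Theorem~\ref{thm:ineq}, the cubic form is bounded on \(J+[-3,3]^r\). Taking third differences bounds its coefficients.

From an arbitrary model, run the \(L\)-minimal model program. Every class \(\beta_j\) in Lemma~\ref{lem:flop} has \(J\cdot\beta_j\ge1\). The sum of these numbers over all steps is the change in \(\gamma(J)\), which is bounded. Each vector \((S_i\cdot\beta_j)_i\) is proportional to one from Lemma~\ref{lem:rays}, so it is bounded too. Hence the cubic form changes by a bounded amount.
\end{proof}

\subsection{A bounded polarization}

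\begin{proposition}\label{prop:pol}
There is a model on which \(L\) is nef, with an ample divisor \(A\) such that all \(A^2\cdot S_i\) and \(A\cdot S_i\cdot S_j\) are bounded.
\end{proposition}

\begin{proof}
We construct a polarization on one model and carry it through a bounded number of flops.

\smallskip\noindent\emph{(i) The initial model.}
The minimal model program for \(\sum S_i\) contracts exactly the \(S_i\). It ends with a \(\Q\)-factorial \(U\to Y\) whose closed fiber has dimension at most one. Since \(R\) is complete, \(U\) has a globally generated line bundle \(D_0\) of degree one on each curve of that fiber \cite[Section~3.4]{VdB}. If \(U=Y\), take \(D_0=0\).

Choose a model \(X\) dominating \(U\). The \(S_i\) are its exceptional divisors over \(U\), and they span \(N^1(X/U)\). So \(-G\) is ample over \(U\) for some standard divisor \(G\), which is then effective. By Lemma~\ref{lem:rays}, the divisor \(A_0=mD_0-G\) is ample for some bounded \(m\).

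We have \(D_0^2\cdot S_i=0\). The numbers \(D_0\cdot S_i\cdot S_j\) are intersection numbers of monodromy orbits of curves on the minimal resolution of a Du Val singularity, so they are bounded. By Lemma~\ref{lem:cubic}, the numbers \(A_0^2\cdot S_i\) and \(A_0\cdot L\cdot S_i\) are bounded. A compact curve \(C\) not contained in \(S=\bigcup S_i\) maps birationally to a curve of \(U\). It therefore satisfies \(A_0\cdot C\le m\).

\smallskip\noindent\emph{(ii) Scaling.}
Put \(A_\lambda=A_0+\lambda L\), and increase \(\lambda\) from \(\lambda_0=0\). When \(A_\lambda\) ceases to be ample, it defines a contraction on which \(J\) is relatively ample. This contraction is small, since \(|m_0L|\) has no fixed divisor. We flop it by Lemma~\ref{lem:flop} and continue. Each flop raises \(\gamma(J)\), so the number of thresholds \(\lambda_1<\dots<\lambda_q\) is bounded. On the last model \(L\) is nef, and \(A_\lambda\) is ample for \(\lambda>\lambda_q\).

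Let \(v_i(\lambda)=A_\lambda^2\cdot S_i\), computed on the current model. At a threshold \(A_\lambda\) is pulled back from the contraction, so \(v_i\) and \(v_i'=2A_\lambda\cdot L\cdot S_i\) are continuous. Between thresholds, \(v_i''=2L^2\cdot S_i\) is bounded. Thus \(v_i\) and \(v_i'\) are bounded whenever \(\lambda\) is.

Suppose \(\lambda_j\) is bounded, and let \(C\) be a curve flopped at \(\lambda_{j+1}\). Since \(J\cdot C\ge1\), we have \(\lambda_{j+1}-\lambda_j\le A_{\lambda_j}\cdot C\). If \(C\subset S_i\), then \(C\) lies in the intersection of \(S_i\) with a general member of \(|m_0L|\). Hence \(A_{\lambda_j}\cdot C\le m_0v_i'(\lambda_j)/2\). If \(C\not\subset S\), then \(C\) comes from the initial model, since the curves created by the flops are \(J\)-negative and lie in \(S\). Its \(A_\lambda\)-degree is continuous and nonincreasing in \(\lambda\), so \(A_{\lambda_j}\cdot C\le m\). By induction \(\lambda_q\) is bounded.

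Take \(A=A_\lambda\) for the least integer \(\lambda>\lambda_q\). Since \(L\pm S_j\) is nef, we have \(|A\cdot S_i\cdot S_j|\le A\cdot L\cdot S_i\), which is bounded.
\end{proof}

\subsection{Deformation classes}

\begin{proof}[Proof of Theorem~\ref{thm:fin}]
Take \(X,J,A\) as in Proposition~\ref{prop:pol}, and replace \(A\) by the very ample divisor \(m_0A\). The Hilbert polynomial of \(nJ\) is
\[
 \chi(nJ,qA)=\chi(\cO_{nJ})+\tfrac12q^2n\,A^2\cdot J-\tfrac12qn^2A\cdot J^2 .
\]
For fixed \(n\) it takes finitely many values. By vanishing, its value at \(q=1\) is \(h^0(nJ,A)\). So the schemes \(nJ\) lie in finitely many Hilbert schemes, which proves (1). For (2), assume that \(X\) is regular.

\smallskip\noindent\emph{(i) Uniform vanishing.}
We claim that \(H^2(J,T_X(jL))=0\) for all \(j\) beyond a bounded integer. The bundle \(\Omega_X(2A)\) is globally generated, hence so is \(T_X(4A)=\Lambda^2(\Omega_X(2A))\). It therefore suffices to treat \(H^2(J,jL-4A)\). We filter \(J\) by adding one component at a time and apply Serre duality. It is then enough that
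\[
 A\cdot S_i\cdot(D+4A-jL)<0\qquad\text{for all \(i\) and all }0\le D\le J .
\]
The divisor \(L\) is not numerically trivial on \(S_i\), since \(L+S_i\) is nef and \(S_i\) is not. Thus \(A\cdot L\cdot S_i\ge1\), and the claim follows.

For some \(n\ge2\) depending only on \(r\), the pair \(J\subset nJ\) therefore has the following properties. Here \(T\) is the dual of \(\Omega_{nJ}|_J\).
\begin{enumerate}
\item[(a)] The scheme \(J\) is connected. Locally, \(J\) and \(nJ\) are given by \(f=0\) and \(f^n=0\) in a smooth threefold.
\item[(b)] The conormal bundle \(L\) is \(\omega_J^{-1}\), the bundle \(m_0L\) is generated, and \(L^2\cdot J>0\).
\item[(c)] \(H^1(J,jL)=H^2(J,jL)=0\) for \(j\ge0\), and \(H^2(J,T(jL))=0\) for \(j\ge n\).
\end{enumerate}
Any smooth formal threefold extending a pair with these properties is the completion of a crepant resolution. Indeed, by (c) the bundle \(A\), the sections of \(m_0L\), and a trivialization of the canonical bundle all extend. Step (iv) of the proof of Theorem~\ref{thm:formal} then applies.

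\smallskip\noindent\emph{(ii) Extension of families.}
For \(j\ge n\), an extension of \(jJ\) to \((j+1)J\) exists locally and is locally unique, with automorphism sheaf \(T(jL)\). By (c) it exists globally, and \(H^1(J,T(jL))\) acts transitively on the extensions. The same holds for families over an affine base.

Two resolutions with the same pair \(J\subset nJ\) are therefore joined by a family over \(\mathbb A^1\). To construct it, extend the constant family one order at a time. At each order, correct it by a linear function with values in \(H^1(J,T(jL))\), so that the fibers over \(0\) and \(1\) are the given ones.

\smallskip\noindent\emph{(iii) Noetherian induction.}
The pairs \(J\subset nJ\) that occur form a subset of a flag Hilbert scheme of finite type. Let \(H\) be an irreducible component of its closure. Properties (a)--(c) hold on a dense smooth affine open subset of \(H\). For (c), which involves infinitely many \(j\), let \(\phi\) be the morphism defined by \(m_0L\). Apply generic flatness and base change to the finitely many sheaves \(R^i\phi_*\cO(jL)\) and \(R^i\phi_*T(jL)\) with \(0\le j<m_0\). After shrinking, all the dimensions in (c) are constant, so they vanish.

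By (ii), the family of pairs over this open set extends to a family of crepant resolutions. Again by (ii), all resolutions whose pairs lie in this open set are deformation equivalent. Noetherian induction on the remaining pairs leaves finitely many classes.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bi} S.~Bi, \emph{On the Type E case of the Brown--Wemyss realization conjecture}, arXiv:2611.25467.
\bibitem{Birkar} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).
\bibitem{BW21} G.~Brown and M.~Wemyss, \emph{Local normal forms of noncommutative functions}, arXiv:2111.05900.
\bibitem{BW26} G.~Brown and M.~Wemyss, \emph{The classification of smooth 3-fold flops}, arXiv:2610.31073.
\bibitem{Friedman} R.~Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. 274 (1986).
\bibitem{Fujiki} A.~Fujiki, \emph{On the blowing down of analytic spaces}, Publ. RIMS 10 (1975).
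\bibitem{Grauert} H.~Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).
\bibitem{Gross} M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. 308 (1997).
\bibitem{HW} F.~Hidaka and K.~Watanabe, \emph{Normal Gorenstein surfaces with ample anti-canonical divisor}, Tokyo J. Math. 4 (1981).
\bibitem{JKKV} P.~Jefferson, S.~Katz, H.-C.~Kim and C.~Vafa, \emph{On geometric classification of 5d SCFTs}, arXiv:1801.04036.
\bibitem{KatzMorrison} S.~Katz and D.~Morrison, \emph{Gorenstein threefold singularities with small resolutions via invariant theory for Weyl groups}, J. Algebraic Geom. 1 (1992).
\bibitem{KatzNam} S.~Katz and S.~Nam, \emph{Local Gromov--Witten invariants of some simple normal crossing surfaces}, arXiv:2209.13031.
\bibitem{Kawamata} Y.~Kawamata, \emph{Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. 127 (1988).
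\bibitem{Kollar89} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. 113 (1989).
\bibitem{Kollar93} J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).
\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
\bibitem{LM} S.~Lyu and T.~Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.
\bibitem{Nam} S.~Nam, \emph{Local Calabi--Yau 3-folds for some rank 2 shrinkable surfaces}, arXiv:2309.07029.
\bibitem{PS} Yu.~Prokhorov and V.~Shokurov, \emph{The first main theorem on complements: from global to local}, Izv. Math. 65 (2001).
\bibitem{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).
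\bibitem{Reid80} M.~Reid, \emph{Canonical 3-folds}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, 1980.
\bibitem{Reid94} M.~Reid, \emph{Nonnormal del Pezzo surfaces}, Publ. RIMS 30 (1994).
\bibitem{Scott} P.~Scott, \emph{On convex lattice polygons}, Bull. Austral. Math. Soc. 15 (1976).
\bibitem{VdB} M.~Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).
\bibitem{Wilson} P.~M.~H.~Wilson, \emph{Boundedness questions for Calabi--Yau threefolds}, arXiv:1706.01268.
\bibitem{Xu} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).
\end{thebibliography}
\end{document}
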